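\documentclass[12pt,oneside]{amsart}
\usepackage{mathrsfs,amssymb}
\makeatletter \@addtoreset{equation}{section} \makeatother
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\Ks}{K^{\mathrm s}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{discussion}[equation]{}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem*{warning}{Warning}
\renewcommand\labelenumi{(\roman{enumi})}

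\title[Fibers of del Pezzo fibrations]{Multiple fibers of del Pezzo fibrations in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the multiplicities of the fiber components of an $\epsilon$-lc del Pezzo fibration over an arbitrary excellent discrete valuation ring are at most $C\epsilon^{-3}$, where $C$ is an absolute constant. Mixed characteristic, the primes $2,3,5$ and imperfect residue fields are all allowed. We deduce Shokurov's conjecture on the singularities of Fano type fibrations, in every characteristic, when the generic fiber is a geometrically integral surface.
\end{abstract}
\maketitle

\section{Introduction}
Let $R$ be an excellent discrete valuation ring with fraction field $K$, uniformizer $t$ and closed point $o$. By a \textit{weak del Pezzo fibration} we mean a flat projective morphism $f\colon X\to\Spec R$ with $X$ normal, such that $-K_X$ is $\QQ$-Cartier, nef and big, and $X_K$ is a geometrically integral surface with canonical singularities. Always $0<\epsilon\le1$.

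Over the complex numbers, Mori and Prokhorov \cite{MP} showed that a multiple fiber of a terminal del Pezzo fibration has multiplicity at most $6$. This is an instance of a conjecture of Shokurov: on an $\epsilon$-lc Fano type fibration, the log canonical thresholds of the fibers are bounded away from zero. In characteristic zero the conjecture was proved by Birkar \cite{Bi}. See \cite{AB} for toric fibrations, \cite{HJL}, \cite{Ch} for relative dimension one, and \cite{BDY} for related polynomial estimates.

The argument of \cite{MP} rests on vanishing theorems, on cyclic covers and on the classification of terminal points. That of \cite{Bi} rests on complements and toroidal models. In small characteristic these tools are missing. A fiber can be wildly ramified, the general fiber can be non-normal (cf.\ \cite{BT}), and a terminal threefold need not be Cohen--Macaulay \cite{To}. We show that boundedness holds nevertheless.

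\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. If $f\colon X\to\Spec R$ is a weak del Pezzo fibration and $X$ is $\epsilon$-lc, then $(X,\,c\epsilon^3f^*o)$ is lc. In particular, every component of $f^*o$ has multiplicity at most $1/(c\epsilon^3)$.
\end{theorem}

This follows from a statement about pairs. Call a normal projective geometrically integral surface $S$ \textit{$d$-bounded} if it has a very ample divisor $H$ with $H^2\le d$ and $|-dK_S-H|\neq\emptyset$.

\begin{theorem}\label{pairs}
For each $d$ there is $c(d)>0$ with the following property. Let $f\colon X\to\Spec R$ be flat and projective with $X$ normal, and let $B$ be a $\QQ$-divisor with $K_X+B\sim_\QQ0$. Assume that
\begin{enumerate}
\item $B_K\ge0$, the pair $(X_K,B_K)$ is klt, and $X_K$ has a birational morphism onto a $d$-bounded surface;
\item every divisor over $X$ with center in $f^{-1}(o)$ has log discrepancy at least $\epsilon$ with respect to $(X,B)$.
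\end{enumerate}
Then $(X,\,B+c(d)\epsilon^3f^*o)$ is sub-lc.
\end{theorem}

The exponent $3$ in Theorem \ref{pairs} is optimal (Example \ref{ex}).

\begin{corollary}[Shokurov's conjecture in relative dimension two]\label{cor}
Let $X\to Z$ be a contraction of normal varieties over a field of characteristic $p\ge0$, whose generic fiber is a geometrically integral surface. Let $(X,B)$ be $\epsilon$-lc, with $K_X+B\sim_\QQ0$ over $Z$ and $-K_X$ big over $Z$. Then the coefficients of the discriminant b-divisor are at most $1-\delta$, where $\delta>0$ depends only on $\epsilon$ and $p$.
\end{corollary}

\begin{warning}
We do not compute $c$. In particular, we do not claim that the bound $6$ of \cite{MP} survives in positive characteristic.
\end{warning}

Here is the plan. Let $v$ be a suitable valuation computing the threshold. We show that $v$ is monomial in two functions of bounded degree on the generic fiber. Dirichlet's theorem then gives a nearby valuation of small multiplicity and small log discrepancy, as it does in the toric case. The new difficulty is that the reduction of every function of bounded degree might be a constant of huge inseparable degree. We exclude this in \S\ref{sect-wild} by a trace computation on a unipotent group. In \S\ref{sect-two} we pass from one function to two. The theorems are proved in \S\ref{sect-proof}.

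We use the weight function of Musta\c t\u a--Nicaise \cite{MN} and its Laplacian on curves \cite{BN}. For its relation with the different see \cite{CTT}, \cite{Wa}. The pruning argument in Lemma \ref{curve} is in the spirit of \cite{AW}, and the model in Proposition \ref{model} is an analogue of the special degenerations of \cite{LX}.

\section{Preliminaries}
\begin{discussion}\textbf{Valued fields.}
Our base fields $F$ are discretely valued, with values in $\QQ$ and with excellent valuation ring $\OOO_F$. Write $\pi_F$ for a uniformizer, $\widetilde F$ for the fraction field of the associated graded ring, and $\tilde x$ for the initial form of $x$. Let $E/F$ be finitely generated and separable. An extension $v$ of the valuation to $E$ is \textit{divisorial} if the residue extension has the same transcendence degree as $E/F$. Its restriction to any intermediate field is again divisorial. Put
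\[
\mu(v/F):=\text{the degree over $\widetilde F$ of its algebraic closure in $\widetilde E$.}
\]
This algebraic closure is spanned by initial forms, and $\mu$ does not increase on passing to a subfield of $E$. Elements $x_i\in E$ are \textit{independent over $F$} if the $\tilde x_i$ are algebraically independent over $\widetilde F$. Equivalently, $v$ is a Gauss valuation in the $x_i$ on the field they generate.

Every divisorial valuation of $F(x)$ is induced by a Gauss valuation with $v(x-\alpha)=r$, where $\alpha$ lies in a valued separable closure of $F$ and $r\in\QQ$. We denote it by $u_{\alpha,r}$.

If $E$ is the function field of a geometrically integral variety, then $E\otimes_F\hat F\to\hat E$ is injective, by comparing transcendence degrees. So a finite-dimensional $F$-subspace of $E$ has an orthogonal basis adapted to any given flag.
\end{discussion}

\begin{discussion}\textbf{Weights.}
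Let $\theta\ne0$ be an $N$-canonical form of $E/F$. Its \textit{weight} $\wt_{v/F}(\theta)$ is $1/N$ times its value with respect to the lattice $\bigl(\pi_F\pi_E^{-1}\omega_{\OOO_E/\OOO_F}\bigr)^{\otimes N}$. Suppose that $v(t)=1$ and that $\dv\theta=-NB$ on a normal $R$-model $X$. If $v$ corresponds to a divisor of multiplicity $m(v)$ in the fiber and of log discrepancy $a(v)$ for $(X,B)$, then
\begin{equation}\label{eq-a}
\wt_{v/K}(\theta)+1=a(v)/m(v).
\end{equation}
A \textit{minimizer} of $\theta$ over $F$ is a divisorial valuation of least weight. For finite $E/F$ the weight of $1$ is the logarithmic different $\delta(E/F)\ge0$. It vanishes for tame extensions. The description of the inverse different by the trace \cite[Ch.~III]{Se} gives
\begin{equation}\label{eq-tr}
\delta(E/F)=\min_{a\in\hat E^*}\bigl(v(\Tr_{\hat E/\hat F}a)-v(a)\bigr).
\end{equation}
We abbreviate $\theta\otimes\eta^{\otimes N}$ to $\theta\wedge\eta$.
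\end{discussion}

\begin{lemma}\label{wt}
\begin{enumerate}
\item Weights are additive in towers of separable extensions.
\item If $L/F$ is finite Galois and $\bar v$ extends $v$ to $EL$, then
\[
\wt_{\bar v/L}(\theta)=\wt_{v/F}(\theta)+\delta(EL/E)-\delta(L/F)\le\wt_{v/F}(\theta).
\]
\item Let $E=F(x_1,\dots,x_n)$ and $dx=dx_1\wedge\dots\wedge dx_n$. Let $\zeta_i$ be affine coordinates over $L$ with $d\zeta=dx$. Then $\wt_{v/F}(dx)\ge\sum\bar v(\zeta_i)$. Equality holds if $L=F$ and the $\zeta_i$ are independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the transitivity of relative dualizing modules, and it gives the equality in (ii). The trace of $\hat L/\hat F$ is a sum of traces of $\widehat{EL}/\hat E$ applied to conjugates. Hence $\delta(L/F)\ge\delta(EL/E)$ by \eqref{eq-tr}. By (ii) we may take $L=F$ in (iii). Then (iii) says that $(\PP^1)^n_{\OOO_F}$, with its toric boundary and closed fiber, is lc, and that toric valuations are lc places.
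\end{proof}

Projective log resolutions of our threefolds exist by \cite{CP}. We need the following part of the minimal model program, valid in all residue characteristics.

\begin{theorem}[\cite{HW}, \cite{TY}]\label{mmp}
Let $\XX$ be a normal $\QQ$-factorial threefold, flat and projective over $R$. Let $\Delta$ be a boundary such that $\lfloor\Delta\rfloor$ contains the reduced closed fiber.
\begin{enumerate}
\item $(\XX,\Delta)$ has a $\QQ$-factorial dlt modification.
\item If $(\XX,\Delta)$ is dlt and $K_\XX+\Delta$ is $\QQ$-linearly equivalent to a divisor supported on the closed fiber, then a $(K_\XX+\Delta)$-MMP over $R$ can be run and terminates.
\end{enumerate}
\end{theorem}
Over curves over perfect fields see \cite[Corollary 1.4, Theorem 1.6]{HW}. In general (i) follows from \cite[Theorem 1.2]{TY}. In (ii) each negative ray is negative on one component of the closed fiber, and hence positive on another. So one needs only the cone theorem, pl-contractions, pl-flips with an ample boundary component, and special termination. For these see \cite[Theorem 1.3 and \S4]{TY}.

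\begin{notation}\label{not}
Until the end of \S\ref{sect-wild}, the field $K$ is complete with separably closed residue field, $v(t)=1$, and $\Ks$ is a separable closure of $K$. Let $S$ be a $d$-bounded surface over $K$, let $E=K(S)$, and let $S'\to S$ be the minimal resolution. Take $H$ effective and put $V_l=H^0(S,lH)\subset E$. Then $\dim V_l\ge l^2/2$.

A rational pluricanonical form is \textit{admissible} if it has no zeros on $S$. It then has none on $S'$, since $K_{S'}$ is nef over $S$. Fix a $d$-canonical form $\theta_0$ with $\dv\theta_0\le-H$. Thus $\theta_0^l/y$ is admissible for $0\ne y\in V_l$. Fix also an admissible $N$-canonical form $\theta$ such that $(S,-\frac1N\dv\theta)$ is klt.

The letter $C$ denotes positive constants that depend only on $d$, unless stated otherwise. They never depend on $N$ or on the fields.

By adjunction $-K_S\cdot H\le d+2$. If $x_1,x_2\in V_l$ and $dx_1\wedge dx_2\ne0$, then the poles of this form are bounded by $3lH$. Hence the polar divisor of the function $\theta/(dx_1\wedge dx_2)^N$ has degree at most $ClN$. We can always achieve $dx_1\wedge dx_2\neq0$ without changing the initial forms of the $x_i$, by adding small multiples of elements of $V_1$.
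\end{notation}

\section{Preparations}
\begin{lemma}\label{curve}
Let $\Gamma$ be a regular integral projective curve over a valued field $F$, with $\deg\omega_\Gamma\le d$. Let $x$ be a separating function of degree at most $d$, and let $\eta=h\,(dx)^N$ with $\deg h\le dN$. Let $v$ be a divisorial valuation of $F(\Gamma)$. All weights below are over $F$.
\begin{enumerate}
\item If $v$ is a minimizer of $\eta$, then $\mu(v/F)\le C$.
\item If $v$ extends $u=u_{\alpha,r}$ and $r'<r$, then $u'=u_{\alpha,r'}$ has an extension $v'$ with
\[
\wt_{v'}(\eta)-\wt_v(\eta)\le C(r-r')+\tfrac1d\bigl(\wt_{u'}(dx)-\wt_u(dx)\bigr).
\]
\item If $v$ extends $u_{0,r}$, then every $u_{0,r'}$ has an extension $v'$ with $\wt_{v'}(\eta)-\wt_v(\eta)\le C|r-r'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F$ is complete and $v(\pi_F)=1$. Mark the zeros and poles of $x$ and of $dx$. There are at least two marked points, and their total degree is at most $C$. Take a regular model on which $v$ is a divisor and on which the fiber and all horizontal divisors under consideration have simple normal crossings. Its dual graph has a vertex for each fiber component $D_i$, of multiplicity $m_i$, and an edge for each node. It also has an infinite edge, or \textit{leg}, for each marked point. Horizontal curves are given multiplicity $0$.

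For a function, let $a_i$ be its order along $D_i$. For an $N$-canonical form, let $a_i$ be $1$ plus $1/N$ times its order. If $e$ is the edge given by a point $P\in D_i\cap D_j$, define the \textit{flux} from $D_i$ along $e$ as $\deg P\cdot(m_ia_j-m_ja_i)$. The points of $e$ are the monomial valuations at $P$. For a suitable length on $e$, the flux is the slope of the value, respectively of the weight.

At a divisorial interior point $w$ of $e$, the graded field is purely transcendental over the residue field of $P$, generated by two local parameters. Therefore
\[
\mu(w/F)=\mu(e):=\deg P\cdot\gcd(m_i,m_j).
\]
Moreover, a nonzero flux of a function $\varphi$ is, up to sign, the degree of this graded field over $\widetilde F(\tilde\varphi)$.

The outgoing fluxes of $\varphi$ at a vertex sum to zero, if we count legs at its zeros and poles. They all vanish exactly when $\tilde\varphi$ is algebraic over $\widetilde F$ at that vertex. Summing over a superlevel set shows that they are at most $\deg\varphi$. Since algebraic initial forms have zero flux, their values lie in $\gcd(m_i,m_j)^{-1}\ZZ$. So $\mu$ at a vertex is at most $\mu(e)$ for each adjacent $e$. By adjunction, the outgoing fluxes of $dx$ at $D_i$ sum to $m_i(\deg\omega_{D_i}+\sum\deg P)$.

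\textit{Pruning.} Call the sum of the outgoing fluxes of $dx$ along the edges not yet deleted the \textit{mass} of a vertex. Repeatedly delete a vertex of negative mass that has no leg and only one remaining edge $e$, together with $e$. We claim that its mass is then $-\mu(e)$.

Let $D$ be a vertex of multiplicity $m$, and put $k=h^0(\OOO_D)$. For a node $P$ of $D$ put $k_P=\deg P/k\in\ZZ$ and $n_P=m/\gcd(m,m_P)$, where $m_P$ is the multiplicity of the other branch. By induction the mass of $D$ is
\begin{equation}\label{eq-mass}
mk\Bigl(2g-2+\sum_{\text{remaining}}k_P+\sum_{\text{deleted}}k_P(1-1/n_P)\Bigr),
\end{equation}
where $g\ge0$ is the genus of $D$ over $H^0(\OOO_D)$. Intersecting $D$ with the fiber gives
\begin{equation}\label{eq-cong}
\textstyle\sum k_Pm_P\equiv0\mod m.
\end{equation}
If $D$ is about to be deleted, then $g=0$ and $k_P=1$ on $e$. Also at most one deleted node has $n_P>1$, and this node has $k_P=1$. The mass is $-mk/n$ with $n=\max n_P$ over the deleted nodes ($n=1$ if there are none). By \eqref{eq-cong} this equals $-\mu(e)$, as claimed.

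What remains is a connected graph containing the legs, the \textit{core}. By \eqref{eq-mass} its masses are nonnegative. Their sum is the total flux along the legs, so it is at most $C$. Summing over superlevel sets, we see that the fluxes of $dx$ on the core are at most $C$ in absolute value.

We also have $\mu(e)\le C$ on the core. Indeed, this is clear for legs. A positive mass \eqref{eq-mass} is at least $m\deg P/12$ for every remaining node $P$, so the bound holds next to a vertex of positive mass. A vertex of mass zero has at most two remaining edges. If it has two, they have the same $\mu$, by \eqref{eq-mass} and \eqref{eq-cong}. As the core is connected and has legs, every core edge is joined through such vertices to a leg or to a vertex of positive mass.

To summarize, on the core both $\mu(e)$ and the flux of $dx$ are bounded. Off the core, the flux of $dx$ towards the core is $-\mu(e)$. The fluxes of $\eta$ and $dx$ differ by at most $d$.

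(i) If $\mu(v/F)$ is large, then $v$ was deleted, and the weight of $\eta$ decreases from $v$ towards the core.

(ii) Let $\Pi$ be the minimal polynomial of $\alpha$, of degree $M$. The valuations $u_{\alpha,\rho}$ are exactly those for which $\widetilde\Pi$ is transcendental. The value $y$ of $\Pi$ at $u_{\alpha,\rho}$ increases with $\rho$, with slope at most $M$. Starting at $v$, follow edges on which $\Pi(x)$ has negative flux. This path lies over the ray $\{u_{\alpha,\rho}\}$ and reaches some $v'$ over $u'$.

On $\PP^1$ the flux of $\Pi$ along this ray towards $\infty$ is $-M$. That of $dx$ is $-\mu_0$, where $\mu_0=\mu(u_{\alpha,\rho}/F)$; one sees this by blowing up points of $\PP^1_{\OOO_F}$. On our path the flux of $\Pi(x)$ is $-nM$ with $1\le n\le d$, and $\mu(e)\ge\mu_0$. Off the core the path runs towards the core, because deleted trees carry no poles of $x$. So the flux of $\eta$ is everywhere at most $C-\mu_0$. Thus, per unit decrease of $y$, the weight of $\eta$ changes by at most $C/M-\mu_0/(dM)$, while that of $dx$ on $\PP^1$ changes by $-\mu_0/M$. Integrating gives (ii).

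(iii) Follow edges on which the flux of $x$ has the required sign. On them $\mu(e)\le d$, so the flux of $\eta$ is bounded. The flux of $x$ is a nonzero integer.
\end{proof}

\begin{lemma}\label{surface}
Let $\Sigma$ be a regular integral projective surface over a field, and let $Q$ be the class of a pencil without fixed components. Suppose that $K_\Sigma+\Delta+\lambda Q\equiv0$ with $\Delta\ge0$. If $Q^2=0$, suppose also that the components of $\Delta$ on which $Q$ is positive have coefficients at most $1$. Then $\lambda\le3$.
\end{lemma}
\begin{proof}
An integral curve $\Gamma$ with $Q\cdot\Gamma>0$ satisfies
\[
(K_\Sigma+\Gamma)\cdot\Gamma\ge-2h^0(\OOO_\Gamma)\ge-2\,Q\cdot\Gamma .
\]
If $Q^2>0$, the generic member of the pencil gives $\lambda\le3$.

Let $Q^2=0$ and $\lambda>2$. No curve has $Q\cdot\Gamma>0$ and $\Gamma^2\le0$, for such a curve would satisfy $(K_\Sigma+\Gamma)\cdot\Gamma\le(K_\Sigma+\Delta)\cdot\Gamma=-\lambda Q\cdot\Gamma$. So the $K_\Sigma$-MMP \cite{Ta} contracts only curves orthogonal to $Q$, and it preserves the hypotheses. We may therefore assume that $\Sigma$ is a Mori fiber space, necessarily with $\rho=2$. Then every curve has nonnegative square, so $\Delta$ is nef. Hence $K_\Sigma$ is negative on the extremal ray not spanned by $Q$. That ray is spanned by a curve with $Q\cdot\Gamma>0$ and $\Gamma^2\le0$, a contradiction.
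\end{proof}

\begin{proposition}\label{model}
The form $\theta$ has a minimizer $v$ such that
\begin{enumerate}
\item $S'$ has a normal projective $R$-model $\XX$ whose closed fiber has $v$ as its only component;
\item $v$ has only one extension $\bar v$ to $E\Ks$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\theta$ is klt, its minimizers exist and are monomial on a log resolution. Choose $1=y_0,y_1,\dots,y_k\in V_l$, for some large $l$, whose values separate the minimizers. For this it is enough that their ratios determine the values of the ideal sheaves of all strata. Take a log resolution of $\theta$ and of all $\theta_0^l/y_j$. For small general rational $\lambda_j>0$, the function
\[
\textstyle(1-\sum\lambda_j)\wt(\theta)+\sum\lambda_j\wt(\theta_0^l/y_j)
\]
is the weight of an admissible klt form $\theta'$. Among the fiber components of the resolution it is minimal at exactly one, say $v$, and $v$ is a minimizer of $\theta$. So $v$ is the only minimizer of $\theta'$. On any model of $S'$, let $\Delta$ be the reduced closed fiber plus the closure of the boundary defined by $\theta'$.

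(i) Take a regular projective model of $S'$ on which $v$ is a divisor, and pass to a dlt modification. The generic fiber does not change. By \eqref{eq-a}, the log canonical divisor is $\QQ$-linearly equivalent to an effective divisor $G$ whose support consists of all fiber components except $v$. Run the MMP of Theorem \ref{mmp}. At the end $G$ is nef, so $G=0$ by Zariski's lemma.

(ii) Let $K_1/K$ be a finite separable extension. Suppose that $v$ has a unique extension $v_1$ to $EK_1$, and that $v_1$ is the only minimizer of $\theta'$ over $K_1$. We claim that $v_1$ does not split in a Galois extension $K_2/K_1$ of prime degree.

Suppose that it splits. By Lemma \ref{wt}(ii), its extensions are exactly the minimizers of $\theta'$ over $K_2$. They are the fiber components of the normalization $\XX_2$ of $\XX\otimes\OOO_{K_2}$. This fiber is connected, and it is connected in dimension one by \cite[XIII.2.1]{SGA}. So two components meet along a curve. At the generic point of that curve $(\XX_2,\Delta)$ is plt, by \eqref{eq-a}. But the reduced boundary of a plt surface pair is regular \cite[2.31]{Ko}. This proves the claim.

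If $K_2/K_1$ is tame, weights are preserved, so $K_2$ satisfies the assumptions made on $K_1$. Now let $L/K$ be finite Galois. By the above, these assumptions hold for its maximal tame subextension $K_1$. The group $\operatorname{Gal}(L/K_1)$ is a $p$-group. A proper decomposition subgroup would lie in a normal subgroup of index $p$, contrary to the claim.
\end{proof}

From now on $v$ and $\XX$ are fixed.

\begin{construction}[Base change]\label{bc}
Let $F=K(s_1,\dots,s_k)$, $k\ge 0$, and choose $\alpha_i\in\Ks$, $r_i\in\QQ$. Extend $\bar v$ to $E\Ks(s_1,\dots,s_k)$ as the Gauss valuation in which $s_i-\alpha_i$ has value $r_i$. This induces a valuation on $F$ and a divisorial valuation $v_F$ on $F(S)$.

The normalization $\XX_F$ of $\XX\otimes\OOO_F$ has $v_F$ as its only fiber component. Indeed, for any component the fields $\widetilde E$ and $\widetilde F$ are algebraically independent over $\widetilde K$. Lift the component to $E\Ks(s_1,\dots,s_k)$, compatibly with the given valuation of $\Ks(s_1,\dots,s_k)$. By Proposition \ref{model}(ii) the lift extends $\bar v$. So it is the Gauss valuation above.
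\end{construction}

\section{From one function to two}\label{sect-two}
\begin{proposition}\label{two}
In the notation of \textup{\ref{bc}}, assume that $v_F$ is a minimizer of $\theta$ over $F$. If some $x\in V_{l_0}\otimes F$ is independent over $F$, then $V_l\otimes F$ contains two elements independent over $F$, where $l$ depends only on $d$ and $l_0$.
\end{proposition}
\begin{proof}
In this proof $C$ may depend on $l_0$. Adjoin to $F$ one more Gauss variable, whose value generates the value group of $v_F$. By Lemma \ref{wt}(i),(iii) the new valuation is again a minimizer, and the conclusion is unaffected. So we may assume that $F$ and $F(S)$ have the same value group.

Let $\kappa$ be the residue field of $F$. Let $\Sigma$ be the minimal resolution of the normalized closed fiber of $\XX_F$. A bar denotes the reduction to $\Sigma$, taken after scaling by an element of $F$. An $n$-canonical form $\eta$ reduces to a rational section $\bar\eta$ of $\omega_{\Sigma/\kappa}^n$. Put
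\[
\Delta(\eta)=-\tfrac1n\dv\bar\eta .
\]
The fiber of $\XX_F$ is irreducible, so this is the crepant pull-back of the different of the boundary defined by $\eta$. Hence $\Delta(\eta)\ge0$ if $\eta$ is admissible \cite[4.5]{Ko}. Since $v_F$ is a minimizer, the coefficients of $\Delta(\theta)$ are at most $1$ \cite[4.8]{Ko}.

Let $Z$ be the regular projective curve whose function field is the algebraic closure of $\kappa(\bar x)$ in $\kappa(\Sigma)$. We may assume $dx\ne0$. Then $v_F$ is also a minimizer on the curve with function field $F(S)$ over $F(x)$. Lemma \ref{curve}(i) gives
\[
\deg_Z\bar x=\mu(v_F/F(x))\le C .
\]

Suppose that the conclusion fails for some large $l$. Then the reductions of the elements of $V_l\otimes F$ form a $\kappa$-subspace $W\subset\kappa(Z)$ of dimension at least $l^2/2$. Let $M$ be the polar divisor of a general $\bar y\in W$. As $W\subset H^0(Z,M)$, we have
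\begin{equation}\label{eq-M}
\deg M\ge l^2/2-C .
\end{equation}

Consider the function $\varphi=\theta^d/\theta_0^N$. Its polar divisor has degree at most $CN$. Let $\nu$ be the degree of $\bar\varphi$ on the generic fiber of $\Sigma\dashrightarrow Z$. If $\nu>0$, B\'ezout's theorem gives
\[
\nu\deg M=[\kappa(\Sigma):\kappa(\bar y,\bar\varphi)]\le[F(S):F(y,\varphi)]\le ClN .
\]
So in any case $\nu\le CN/l$. Now $\Delta(\theta_0)=\Delta(\theta)+\frac1{dN}\dv\bar\varphi$. Hence the components of $\Delta(\theta_0)$ that dominate $Z$ have coefficients at most $1+C/l$. These coefficients lie in $\frac1d\ZZ$, so for large $l$ they are at most $1$.

For every nonzero $y\in V_l\otimes F$ the divisor
\[
\Delta(\theta_0^l/y)=\Delta(\theta_0)+\tfrac1{dl}\dv\bar y
\]
is effective. Taking the minimum over $y$, we find that $\Delta:=\Delta(\theta_0)-\frac1{dl}M_\Sigma$ is effective, where $M_\Sigma$ is the pull-back of $M$. Let $Q$ be the class of the pencil defined by $\bar x$. Then
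\[
K_\Sigma+\Delta+\lambda Q\equiv0,\qquad\lambda=\frac{\deg M}{dl\deg_Z\bar x}.
\]
Lemma \ref{surface} gives $\lambda\le3$. Together with \eqref{eq-M} this bounds $l$.
\end{proof}

\section{Wild constants}\label{sect-wild}
\begin{proposition}\label{wild}
Let $g\in V_1$ be nonconstant. Then $\mu(v|_{K(g)}/K)\le C$.
\end{proposition}

In residue characteristic zero this number is $1$, by Proposition \ref{model}(ii). In general we show that a large value would allow us to lower the weight. The proof occupies this section.

\begin{discussion}\textbf{Making the disc rational.}
On $\Ks(g)$ the valuation $\bar v$ is a Gauss valuation, say with $\bar v(g-\alpha)=r$. Apply Construction \ref{bc} to $F=K(s)$, with $s-\alpha$ of value $r$. Then $v_F$ is the Gauss extension of $v$ in the variable $s-g$, so $\wt_{v_F/E}(ds)=r$. Any divisorial valuation $w$ of $E(s)$ over $F$ has $\wt_{w/E}(ds)\ge r$, by Lemma \ref{wt}(iii). Moreover
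\[
\wt_{w/F}(\theta)+\wt_{F/K}(ds)=\wt_{w|_E/K}(\theta)+\wt_{w/E}(ds).
\]
Therefore $v_F$ is a minimizer of $\theta$ over $F$.

The element $g-s$ is independent over $F$. By Proposition \ref{two}, the space $V_l\otimes F$ contains two independent elements for some $l\le C$. Fix a basis $y_1=1$, $y_2=g$, \dots, $y_n$ of $V_l$, viewed as a column $y$. Here $n\le C$.
\end{discussion}

\begin{discussion}\textbf{A constant frame.}
Let $U$ be the group of lower triangular unipotent $n\times n$ matrices. Choose $b(s)\in U(F)$ such that $e=b(s)y$ is an orthogonal basis of $V_l\otimes F$ with $e_2=g-s$. For $i>j$ and rational $\tau\ge0$ put
\[
r_{ij}=v_F(e_i)-v_F(e_j),\qquad r_{ij}(\tau)=r_{ij}-(i-j)\tau .
\]
Over any valued field, the matrices in $U$ whose $(i,j)$ entry has value at least $r_{ij}(\tau)$ form a subgroup $\UU_\tau$.

Let $s'$ be a second Gauss variable with the same $\alpha$ and $r$. The fields $E(s,s')$ and $K(s,s')$ are Gauss extensions of $E(s)$ and $K(s)$ in the variable $s'-s$. So $b(s)y$ remains orthogonal over $K(s,s')$. By symmetry $b(s')y$ is orthogonal too, with the same values. Hence $b(s)b(s')^{-1}\in\UU_0$. Specializing $s'$ to a general $\Ks$-point of its disc, we obtain
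\[
b_0\in U(L)\quad\text{with}\quad b(s)b_0^{-1}\in\UU_0,
\]
for some finite Galois extension $L/K$.

Let $h\in U$ be a matrix of new variables. Extend $v_F$ to $E(s,h)$ as the Gauss valuation in which $h_{ij}$ has value $r_{ij}$. Put
\[
\beta=h\,b(s),\qquad\zeta=\beta b_0^{-1}.
\]
Let $w_0$ be the induced valuation of $E(\beta)$, the function field of $S\times U$. Write $d\beta$ for the invariant volume form of $U$. By Lemma \ref{wt}, the weight of $\theta\wedge ds\wedge d\beta$ on $E(s,h)=E(s,\beta)$ is $\wt_{v/K}(\theta)+r+\sum r_{ij}$. The weight of $ds$ over $E(\beta)$ is at least $r$. So
\begin{equation}\label{eq-w0}
\wt_{w_0/K}(\theta\wedge d\beta)\le\wt_{v/K}(\theta)+\textstyle\sum r_{ij}.
\end{equation}

Let $\bar u_\tau$ be the Gauss valuation of $L(\zeta)=L(\beta)$ in which $\zeta_{ij}$ has value $r_{ij}(\tau)$. Let $u_\tau$ be its restriction to $K(\beta)$. Since $\zeta=h\cdot b(s)b_0^{-1}$, the valuation $w_0$ extends $u_0$.

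The valuation of $E(s,h)$ is a Gauss extension of $v$, so its extension to $EL(s,h)$ is unique. It follows that for $\sigma\in\operatorname{Gal}(L/K)$ we have
\[
\sigma(\zeta)=\zeta a_\sigma,\qquad a_\sigma=b_0\,\sigma(b_0)^{-1}\in\UU_0(L).
\]
As $\UU_0\subset\UU_\tau$, every $\bar u_\tau$ is Galois invariant. So it is the only extension of $u_\tau$.

Finally, $\beta_{21}=h_{21}-s$ and $r_{21}=r$. Thus $(K(g),v)$ is isomorphic to $(K(\beta_{21}),u_0)$ under $g\mapsto-\beta_{21}$. It therefore suffices to bound $\mu(u_0/K)$.
\end{discussion}

\begin{lemma}\label{slope}
$\wt_{u_\tau/K}(d\beta)\ge\wt_{u_0/K}(d\beta)-C\tau$.
\end{lemma}
\begin{proof}
The initial forms of the entries of $\beta y=he$ generate the same field over $\widetilde{F(h)}$ as those of $e$. So two entries $z_1,z_2$ of $\beta y$ are independent over $K(\beta)$ with respect to $w_0$. After a perturbation as in \ref{not}, the field $E(\beta)$ is finite and separable over $K(\beta,z_1,z_2)$.

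We pass from $u_0$ to $u_\tau$ by changing the values of the $\zeta_{ij}$ one at a time, in order of decreasing $i-j$. Throughout, $z_1$ and $z_2$ remain Gauss variables with fixed values. At every stage the value of $\zeta_{ik}$ is at most the sum of the values of $\zeta_{ij}$ and $\zeta_{jk}$, for $i>j>k$.

Consider the step $(i,j)$ and put $x=\beta_{ij}$. Let $\beta'$ consist of the other entries of $\beta$, with $\beta_{ik}$ replaced by $\beta_{ik}-x\beta_{jk}$ for $k<j$. These generate the invariants of the root subgroup $(i,j)$ acting on the left, and $d\beta=\pm dx\wedge d\beta'$. Define $\zeta'$ in the same way. Then $L(\zeta')=L(\beta')$ and $\zeta_{ij}-x\in L(\beta')$.

By the inequalities just noted, the valuations before and after the step are Gauss valuations in $(\zeta_{ij},\zeta',z_1,z_2)$, and only the value of $\zeta_{ij}$ changes. So they agree on $F'=K(\beta',z_1,z_2)$, and on $F'(x)$ they are given by concentric discs.

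The field $E(\beta)$ is the function field of a curve over $F'$. This curve is a component of the locus in $S\times\mathbb A^1$ cut out by two equations that are linear in $x$, with coefficients in $V_l\otimes F'$. By B\'ezout's theorem and \ref{not}, its canonical degree and the degree of $x$ are at most some $d'\le C$, and the degree of $\theta/(dz_1\wedge dz_2)^N$ on it is at most $d'N$. So Lemma \ref{curve}(ii) applies to the step.

Starting from $w_0$ and adding up the steps, we get a valuation $w$ of $E(\beta)$ that extends $u_\tau$ and satisfies
\[
\wt_{w/K}(\theta\wedge d\beta)\le\wt_{w_0/K}(\theta\wedge d\beta)+C\tau+\tfrac1{d'}\bigl(\wt_{u_\tau/K}(d\beta)-\wt_{u_0/K}(d\beta)\bigr).
\]
On the other hand, $v$ is a minimizer. So Lemma \ref{wt}(i),(iii) gives
\[
\wt_{w/K}(\theta\wedge d\beta)\ge\wt_{v/K}(\theta)+\textstyle\sum r_{ij}(\tau).
\]
Comparing with \eqref{eq-w0} proves the lemma.
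\end{proof}

\begin{discussion}\textbf{The trace.}
Let $\delta(\tau)$ be the logarithmic different of $\bar u_\tau$ over $u_\tau$. By Lemma \ref{wt},
\[
\wt_{u_\tau/K}(d\beta)=\textstyle\sum r_{ij}(\tau)+\delta(L/K)-\delta(\tau).
\]
So Lemma \ref{slope} implies
\begin{equation}\label{eq-delta}
\delta(\tau)\le\delta(0)+C\tau .
\end{equation}

For a monomial $m=\prod\zeta_{ij}^{k_{ij}}$ put $|m|=\sum(i-j)k_{ij}$ and $r(m)=\sum r_{ij}k_{ij}$, and set
\[
\gamma(m)=\min_{a\in L^*}\Bigl(v\bigl(\textstyle\sum_\sigma\sigma(a)\,m(a_\sigma)\bigr)-v(a)\Bigr)-r(m).
\]
The finite values of $\gamma$ form a discrete set of nonnegative numbers. We claim that
\begin{equation}\label{eq-gamma}
\delta(\tau)=\min_m\bigl(\gamma(m)+\tau|m|\bigr).
\end{equation}
Indeed, denominators can be taken in $K[\beta]$, and the monomials in $\zeta$ are orthogonal. So in \eqref{eq-tr} it is enough to test the elements $a\,m(\zeta)$ with $a\in L$. We have
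\[
\Tr(a\,m)=\textstyle\sum_\sigma\sigma(a)\,m(\zeta a_\sigma).
\]
Expand $m(\zeta a_\sigma)$ as an integral combination of products $m'(\zeta)\,m''(a_\sigma)$. Here $|m'|+|m''|=|m|$ and $r(m')+r(m'')=r(m)$. This gives $\ge$ in \eqref{eq-gamma}. The constant term of the expansion is $m(a_\sigma)$, which gives $\le$.

Let $\tau\to0$ in \eqref{eq-delta} and \eqref{eq-gamma}. We find a monomial $m$ with $|m|\le C$ and $\gamma(m)=\delta(0)$. So for some $a\in L^*$ the polynomial $\psi=\Tr(a\,m)$ satisfies
\[
u_0(\psi)=\bar u_0(a\,m)+\delta(0).
\]

Let $\xi\in K(\beta)$ have an initial form that is algebraic over $\widetilde K$. Since $\bar u_0$ is a Gauss valuation, $\tilde\xi=\tilde c$ for some $c\in L$. Then
\[
\Tr(ca\,m)=\xi\psi+\Tr\bigl((c-\xi)\,a\,m\bigr).
\]
By \eqref{eq-tr}, the last term has larger value than $\xi\psi$. So $\tilde\xi\tilde\psi$ is the initial form of a polynomial in $K[\beta]$ of degree at most $|m|$. Therefore $\mu(u_0/K)$ is at most the dimension of the space of such polynomials, which is bounded. This proves Proposition \ref{wild}. \qed
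\end{discussion}

\section{Proof of the theorems}\label{sect-proof}
\begin{proof}[Proof of Theorem \ref{pairs}]
Both (ii) and the conclusion can be read off from a log resolution. So we may replace $R$ by the completion of its strict henselization. Choose $\theta$ with $\dv\theta=-NB$. We are then in the situation of \ref{not}. Let $v$ be as in Proposition \ref{model}. By \eqref{eq-a}, the threshold to be estimated is $\lambda=\wt_{v/K}(\theta)+1>0$.

Take a nonconstant $g\in V_1$ and put $\mu=\mu(v|_{K(g)}/K)$. By Proposition \ref{wild} we have $\mu\le C$. The polynomials in $g$ of degree at most $\mu$ have an orthogonal basis of $\mu+1$ elements. Their initial forms cannot all be algebraic over $\widetilde K$. So Proposition \ref{two} applies with $F=K$. It gives independent $x_1,x_2\in V_l$ with $l\le C$, and we may assume $dx_1\wedge dx_2\neq0$.

Let $T$ be a positive integer. By Dirichlet's theorem there are integers $1\le q\le T^2$ and $p_1,p_2$ with
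\[
|v(x_i)-p_i/q|\le1/(qT).
\]
Apply Lemma \ref{curve}(iii) to $x_1$ over $K(x_2)$, and then to $x_2$ over $K(x_1)$. We get a divisorial valuation $w$ of $E$ for which $x_1,x_2$ are independent, $w(x_i)=p_i/q$, and
\[
\wt_{w/K}(\theta)+1\le\lambda+C/(qT).
\]
Its multiplicity satisfies $m(w)\le q\,[E:K(x_1,x_2)]\le Cq$. By \eqref{eq-a} and assumption (ii),
\[
\epsilon\le a(w)\le C_1T^2\lambda+C_1/T,
\]
where $C_1\ge1$ depends only on $d$. Taking $T=\lceil2C_1/\epsilon\rceil$ gives $\lambda\ge\epsilon^3/(18C_1^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As before, we may assume that the residue field is infinite. The anticanonical model of $X_K$ is a geometrically integral canonical del Pezzo surface. Such surfaces form a bounded family over $\ZZ$ \cite{BM}, so they are $d$-bounded for an absolute $d$.

On a suitable log resolution $\pi\colon Y\to X$, Kodaira's lemma gives $-\pi^*K_X\sim_\QQ A_\eta+\eta G$ for all small rational $\eta>0$. Here $A_\eta$ is ample, and $G\ge0$ is fixed and has simple normal crossings with the fiber and the exceptional divisors. For large divisible $n$, choose $D\in|nA_\eta|$ transversal to all strata in the closed fiber. Put $B=\pi_*(\eta G+D/n)$. For small $\eta$ the pair $(X,B)$ is $\epsilon/2$-lc, and $K_X+B\sim_\QQ0$. Since $B\ge0$, Theorem \ref{pairs} gives the result.
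\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The generic fiber is of del Pezzo type. Its anticanonical model is a geometrically integral $\epsilon$-lc del Pezzo surface. These surfaces are bounded, by \cite{BM} for $p\ne2,3,5$ and by \cite{BD} in general. So they are $d$-bounded with $d=d(\epsilon,p)$.

Let $R$ be the local ring of a prime divisor over $Z$. Apply Theorem \ref{pairs} to the crepant pull-back of $(X,B)$ to the normalized main component of $X\times_Z\Spec R$. The coefficient of the discriminant at this divisor is $1$ minus the threshold of the fiber. So we may take $\delta=c(d)\epsilon^3$.
\end{proof}

\section{An example}
\begin{example}\label{ex}
We show that the exponent in Theorem \ref{pairs} cannot be lowered, for any $R$ with infinite residue field and $X_K=\PP^2$. Let $a\in\mathbb R^2$ be badly approximable. This means that $\|ka-n\|\ge\gamma k^{-1/2}$ for some $\gamma>0$, all $k\ge1$ and all $n\in\ZZ^2$. Fix a small rational $\lambda>0$. Choose $a'\in\QQ^2$ so close to $a$ that $\|ka'-n\|\ge\frac\gamma2k^{-1/2}$ for $k\le1/\lambda$.

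Let $X$ be the toric $R$-model of $\PP^2$ whose only vertical ray is spanned by $(a',1)$, and let $F_o$ be its reduced fiber. Let $\phi$ be the gauge function of the triangle with vertices $(1,0)$, $(0,1)$, $(-1,-1)$. For the sub-pair $(X,F_o-\lambda f^*o)$, the toric divisor with primitive vector $(n,k)$, $k\ge1$, has log discrepancy
\[
\phi(n-ka')+\lambda k\ \ge\ \gamma'\lambda^{1/3},
\]
where $\gamma'>0$ does not depend on $\lambda$.

The divisor $-(K_X+F_o)$ is ample. As in the proof of Theorem \ref{main}, we can therefore enlarge $F_o-\lambda f^*o$ to a divisor $B$ that satisfies the hypotheses of Theorem \ref{pairs} with $\epsilon=\frac12\gamma'\lambda^{1/3}$. The threshold of $f^*o$ is then at most $\lambda=(2\epsilon/\gamma')^3$.
\end{example}

\end{document}
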